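# Hyperbolicity of the Feigenbaum fixed point from the triangle inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that the Feigenbaum fixed point is hyperbolic with one unstable direction. It uses only classical complex analysis and the spectral theory of compact operators. A single $L^1$ inequality excludes neutral eigenvalues, bounds the number of unstable eigenvalues by one, and shows that there is one. Exponential convergence in the hybrid class is then a corollary. The proof applies to every fixed or periodic point of quadratic-like renormalization.

## 1. Introduction

### The theorems

Let $f$ be a quadratic-like map with connected filled Julia set $K$, critical point $0$ and repelling $\beta$-fixed point $1$. Suppose that

$$f^p(\lambda z)=\lambda f(z)\quad\text{near }K,\qquad p\ge2,\quad 0<|\lambda|<1. \tag{1}$$

The Feigenbaum fixed point is the case $p=2$, $\lambda=-0.3995\ldots$. Periodic points of renormalization satisfy (1) with larger $p$. As in [S1], the fixed point is given, and its existence is not part of the theorem.

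Let $\Omega\Subset\Omega'$ be domains containing $K$ such that $f$ extends to a bounded holomorphic function on $\Omega'$. Let $\mathcal B$ be the space of functions $v$ continuous on $\overline\Omega$ and holomorphic on $\Omega$ with $v'(0)=0$, under the sup norm. Put $\mathcal B_{nor}=\{g\in\mathcal B:g(1)=1\}$. Near $f$, the iterates of renormalization are

$$\mathcal R^ng(z)=b^{-1}g^{p^n}(bz), \tag{2}$$

where $b$ is the fixed point of $g^{p^n}$ near $\lambda^n$.

**Theorem A.** *For all large $n$, formula (2) defines a compact analytic operator near $f$ in $\mathcal B_{nor}$. Its derivative at $f$ has exactly one eigenvalue of modulus at least $1$. This eigenvalue is algebraically simple and has modulus greater than $1$.*

This spectral property holds for a compact operator if it holds for one of its powers, so the choice of iterate does not matter.

**Theorem B.** *There is $\theta<1$ with the following property. Let $g$ be a quadratic-like map quasiconformally conjugate to $f$ near the filled Julia sets, for example a map in the hybrid class of $f$. Then, for all large $n$, $\mathcal R^ng\in\mathcal B_{nor}$ and $\|\mathcal R^ng-f\|\le C(g)\theta^n$.*

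These contain Theorems 2 and 1 of Smania [S1], respectively.

### Previous proofs

Lanford [La] proved hyperbolicity for period doubling with computer assistance. Eckmann–Epstein [EE] and Jiang–Morita–Sullivan [JMS] constructed an expanding direction. Sullivan [Su] proved convergence in the hybrid class, and McMullen [Mc] proved that it is exponential.

Lyubich [Ly] gave the first complete computer-free proof of hyperbolicity. It uses the rigidity of towers, the codimension-one lamination by hybrid classes, a combinatorial rigidity theorem and the Small Orbits Theorem.

Smania [S1] excludes neutral eigenvalues using parabolic petals in Banach spaces and the $\lambda$-lemma. His proof takes as inputs the convergence in the hybrid class, the absence of invariant line fields on towers and Julia sets, the codimension-one theorem, and the existence of an eigenvalue of modulus at least $1$.

Later, Avila–Lyubich [AL] gave a softer proof of contraction along hybrid classes. Smania [S2] proved hyperbolicity for multimodal maps through a cohomological equation, again building on rigidity theory.

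### What is new

The theorems are known, and the contribution is the proof. It uses none of the results just listed and no numerical estimates. The proof of Theorem A is linear and does not involve quasiconformal maps. Theorem B, formerly an input to hyperbolicity, becomes a consequence. We do not address uniform hyperbolicity of whole horseshoes, which [Ly] and [S2] also prove.

Here is the idea. A left eigenvector with eigenvalue $\mu$, $|\mu|\ge1$, has a Cauchy transform $Q$. Up to an integrable error, $Q\,dz^2$ is invariant under push-forward by $f$. The mass that push-forward loses must therefore be replaced by mass flowing out of the postcritical set. At depth $n$ this set has $p^n$ pieces, but mass leaves through only one of them, and the outflow is $O(1)$.

If $|\mu|>1$ the outflow tends to zero, which gives uniqueness. If $|\mu|=1$ the total loss is finite, so by self-similarity there is asymptotically no cancellation between $Q(z)$ and $Q(-z)$. This is impossible, because these two functions are singular at different points.

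The $L^1$ contraction of push-forward is Thurston's idea [DH2], developed infinitesimally by A. Epstein [Ep]. Cauchy kernels along the critical orbit, and series like (10) below, come from work of Levin–Sodin–Yuditskii [LSY], Levin [Le] and Makienko [Ma]. Section 6 uses Sullivan's Beltrami discs in the spirit of [Ly, AL]. To my knowledge, the outflow estimate (Lemma 3) and its application to the spectrum are new.

## 2. The postcritical set

Choose a quadratic-like representative $f:V\to f(V)$ with $V\Subset\Omega$, and put $U=f^{-1}(V)$. Iterates of $f$ always refer to $f:U\to V$. Write

$$c_k=f^k(0),\qquad d_k=(f^k)'(c_1),\qquad P=\overline{\{c_k:k\ge0\}}.$$

By (1) we have $\lambda K\subset K$, $c_{pk}=\lambda c_k$, and $f^{p^n}(\lambda^nz)=\lambda^nf(z)$ near $K$. Differentiating $f^{pk}(\lambda z)=\lambda f^k(z)$ twice at $0$ gives

$$d_{pk-1}=d_{k-1}/\lambda\qquad(k\ge1). \tag{3}$$

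Thus $d_{p^n-1}\neq0$ for all $n$, so no $d_k$ vanishes and $0$ is not periodic. Since $c_{p^n}=\lambda^nc_1\to0$, the $c_k$ are distinct and $f(P)=P$. The points $\lambda^n$ are periodic and $f^k(\lambda^n)\to c_k$, so $P$ lies in the closure of the periodic points.

The map $f$ is even. Indeed, let $\tau$ be its deck involution. By (1), $\lambda^{-1}\tau(\lambda z)$ is also a nontrivial deck transformation near $0$, so it equals $\tau(z)$. Comparing Taylor coefficients gives $\tau(z)=-z$.

**Lemma 1.** *For all large $n$, the maps $\varphi_{n,j}(z)=f^j(\lambda^nz)$, $0\le j\le p^n$, are defined on $\Omega'$ with values in $V$, and $\varphi_{n,p^n}=\lambda^nf$. Moreover, $\max_j|\varphi_{n,j}-c_j|\to0$ locally uniformly on $\Omega'$.*

*Proof.* Take $n$ with $\lambda^nf(\Omega')\subset V$, and put $N=p^n$. Let $Z$ be the component containing $0$ of $\{z\in\Omega':\lambda^nz\in f^{-N}(V)\}$. On $Z$ we have $f^N(\lambda^nz)=\lambda^nf(z)$. Since $f^N:f^{-N}(V)\to V$ is proper, $Z$ is closed in $\Omega'$. Hence $Z=\Omega'$.

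If the last assertion fails, Montel's theorem gives a sequence $\varphi_{n,j}$ with $n\to\infty$ and a nonconstant limit. The image of the limit is open and meets $P$, so it contains a periodic point $x$. By Hurwitz's theorem, $x\in\varphi_{n,j}(\Omega')$ far along the sequence, so the orbit of $x$ meets $\lambda^nf(\Omega')$. This finite orbit must then contain $0$, a contradiction. ∎

The fixed point $\lambda^n$ of $f^{p^n}$ has multiplier $f'(1)\neq1$, so $b$ in (2) depends analytically on $g$. By Lemma 1, for large $n$ and $g$ near $f$, formula (2) defines uniformly bounded holomorphic functions on a fixed neighbourhood of $\overline\Omega$. Thus $\mathcal R^n$ is compact and analytic.

Fix such an $n$ and **replace $(p,\lambda,\mathcal R)$ by $(p^n,\lambda^n,\mathcal R^n)$**. The first assertion of Lemma 1 now holds for all $n\ge1$.

**Lemma 2.** *For each $n$, the pieces $P_{n,j}=f^j(\lambda^nP)$, $0\le j<p^n$, partition $P$. The set $P$ is totally disconnected, and $P\cap(-P)=\{0\}$.*

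*Proof.* The pieces cover $P$ and are permuted cyclically by $f$. Every orbit in $P$ therefore visits every $\lambda^mP$, and so has $0$ in its closure.

Suppose two pieces of level $n$ meet. Applying $f$ repeatedly, we find $x\in P$ and $0<j<p^n$ with $\lambda^nx\in P_{n,j}$. This piece is closed and $f^{p^n}$-invariant, so it contains every $\lambda^nf^k(x)$, and hence $0$. Thus $f^j(\lambda^ny)=0$ for some $y\in P$. The chain rule gives $f'(y)=(f^{p^n})'(\lambda^ny)=0$. So $y=0$ and $c_j=0$, a contradiction.

By Lemma 1, the diameters of the pieces tend to zero. Distinct points of $P$ thus lie in different pieces of some level, and so do their images. Hence $P$ is totally disconnected and the even map $f$ is injective on $P$. ∎

We use the standard fact that removing a totally disconnected compact set from a plane domain leaves it connected. For real $f$ we have $P\subset\mathbb R$, and the cases we need are evident.

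We fix four sets for the rest of the paper.

- $G$ is the open $\varepsilon$-neighbourhood of $P$, with $\varepsilon$ so small that $G\subset U$ and $\lambda\overline G$ misses the compact set $P\setminus\lambda P$. Then $\lambda G\subset G$, and by induction $P\cap\lambda^nG=\lambda^nP$.
- $\Delta=\{|z|<\varepsilon\}\subset G$.
- $D\Subset U$ is an open neighbourhood of $P$, so small that $f(D)\subset G$ and the sets $f^j(\lambda D)$, $0<j<p$, are at positive distance from $\lambda G$.
- $A=f(D)\setminus D$. This subset of $G$ is at positive distance from $P$.

## 3. Two lemmas on cancellation

Integrals over plane sets are with respect to area. Define

$$f_*q(z)=\sum_{f(y)=z}\frac{q(y)}{f'(y)^2},\qquad \kappa(q)(y)=\frac{|q(y)|+|q(-y)|-|q(y)+q(-y)|}{2}\ \ge0.$$

We set $\kappa(q)=0$ on $f^{-1}(P)=P\cup(-P)$. The *outflow* at depth $n$ is

$$F_n(q)=\int_{\lambda^nA}|q|.$$

**Lemma 3.** *Let $q$ be holomorphic on $V\setminus P$ and bounded outside every neighbourhood of $P$. For $0<t\le1$,*

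$$\int_{V\setminus U}|q|+\int_U\kappa(q)\ \le\ \int_{V\setminus P}|q-tf_*q|+\liminf_{n\to\infty}F_n(q).$$

*Proof.* Put $X=\bigcup_{j=1}^{p^n}f^j(\lambda^nD)$ and $X'=f^{-1}(X)$. Both are open neighbourhoods of $P$. By Lemma 1, $X$ shrinks to $P$ as $n\to\infty$, so we may assume $X\subset U$.

The map $f$ sends each set in the union to the next. The last set is $\lambda^nf(D)$, and $f(\lambda^nD)\subset X$. Therefore

$$X\setminus X'\subset\lambda^nA.$$

Since $f$ is even, a change of variables gives

$$\int_{V\setminus X}|f_*q|=\frac12\int_{U\setminus X'}|q(y)+q(-y)|=\int_{U\setminus X'}\big(|q|-\kappa(q)\big).$$

Put $e=q-tf_*q$ and integrate $|q|\le|e|+|f_*q|$ over $V\setminus X$. We get

$$\int_{V\setminus X}|q|+\int_{U\setminus X'}\kappa(q)\le\int_{V\setminus P}|e|+\int_{U\setminus X'}|q|\le\int_{V\setminus P}|e|+\int_{U\setminus X}|q|+F_n(q).$$

Subtract the finite quantity $\int_{U\setminus X}|q|$ and apply Fatou's lemma. ∎

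**Lemma 4.** *Let $q$ be holomorphic on $\Delta\setminus P$, and let $h_n$ be uniformly bounded holomorphic functions on $\Delta$. If $\int_\Delta\kappa(q+h_n)\to0$, then $q$ extends holomorphically to $\Delta\setminus\{0\}$.*

*Proof.* Let $h$ be a locally uniform subsequential limit of the $h_n$, and put $u=q+h$. We may assume $u\not\equiv0$. By Fatou's lemma, $\kappa(u)=0$. Thus $u(z)/u(-z)$ is a real-valued meromorphic function on the connected set $\Delta\setminus(P\cup-P)$, and so is a constant $c$. The formula $u(z)=c\,u(-z)$ extends $u$ across $P\setminus(-P)=P\setminus\{0\}$. ∎

## 4. The derivative and its dual

### The derivative

For $1\le j\le p$ and $\frac12\le t\le1$, put

$$a_j(x)=\lambda^{-1}(f^{p-j})'(f^j(\lambda x)),\qquad T_jv(x)=a_j(x)\,v(f^{j-1}(\lambda x)),\qquad L_t=\sum_{j=1}^pt^{\,j-p}T_j.$$

Then $L:=L_1$ is the derivative at $f$ of $g\mapsto\lambda^{-1}g^p(\lambda\,\cdot)$. For $[\alpha]:=\alpha\circ f-f'\alpha$ the sum telescopes, giving

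$$L[\alpha]=[\lambda^{-1}\alpha(\lambda\,\cdot)]. \tag{4}$$

In particular, $L$ fixes $w=f-zf'\in\mathcal B$, and $w(1)\ne0$. Varying $b$ in (2) contributes a multiple of $w$ to the derivative. Hence the compact operator

$$\Lambda v=Lv-\frac{Lv(1)}{w(1)}\,w$$

on $\mathcal B$ equals $D\mathcal R_f$ on the tangent space $\{v(1)=0\}$. Since $\Lambda w=0$, it suffices to prove the spectral assertion for $\Lambda$.

Let $\mathcal O$ be the space of germs $v$ of holomorphic functions at $P$ with $v'(0)=0$. The $T_j$ also act on $\mathcal O$. A product of $k$ of them has the form $v\mapsto a\cdot(v\circ\varphi_{k,i})$, with $a$ holomorphic on $\Omega'$. Lemma 1 therefore gives a smoothing property.

**(S)** *For each neighbourhood $W$ of $P$ and each sufficiently large $k$, there is $C$ such that $\|L_{t_1}\cdots L_{t_k}v\|_{\mathcal B}\le C\sup_W|v|$, for all $v\in\mathcal O$ holomorphic on $W$ and all $t_i\in[\frac12,1]$.*

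### Cauchy transforms

A *functional* will mean a linear form $\ell$ on $\mathcal O$ such that

$$\|\ell\|_W=\sup\{|\ell(v)|:v\in\mathcal O\text{ holomorphic on }W,\ \sup\nolimits_W|v|\le1\}$$

is finite for every open neighbourhood $W$ of $P$. Its Cauchy transform

$$Q_\ell(z)=\ell\Big(\frac1{z-f}\Big)$$

is holomorphic on $\mathbb C\setminus P$ and vanishes at infinity. Call $\ell$ *$t$-invariant* if

$$\ell(f'\alpha)=t\,\ell(\alpha\circ f)\quad\text{for every germ $\alpha$ at $P$ with }\alpha(0)=0.$$

Let $Y=(z-c_1)^{-1}H^\infty(V)$, with norm $\|e\|_Y=\sup_V|(z-c_1)e|$. It embeds continuously in $L^1(V)$. Finally, put $Sq(z)=\lambda^2q(\lambda z)$.

**Lemma 5.** *There is a constant $C$ such that the following hold for all $t,t_k\in[\frac12,1]$.*

(a) *If $\ell$ is $t$-invariant and $Q_\ell$ extends holomorphically across $P$, then $\ell=0$.*

(b) *If $\ell$ is $t$-invariant, then $Q_\ell-tf_*Q_\ell$ extends to an element of $Y$ of norm at most $C\|\ell\|_D$.*

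(c) *If functionals satisfy $\nu_k=\nu_{k-1}L_{t_k}$ for $1\le k\le n$, then $S^nQ_{\nu_n}=Q_{\nu_0}+h$ on $G\setminus P$, where $h$ is holomorphic on $G$ and*
$$\sup_G|h|\le C\sum_{k=0}^{n-1}|\lambda|^{2k}\|\nu_k\|_D.$$

*Proof.* (a) By Liouville's theorem, $Q_\ell=0$. Cauchy's formula then gives $\ell(u\circ f)=0$ for every germ $u$ at $P$. Any $v\in\mathcal O$ can be written as $v(0)+f'\alpha$ with $\alpha(0)=0$. Hence $\ell(v)=\ell\big((v(0)+t\alpha)\circ f\big)=0$.

(b) For $z\in V\setminus P$, put

$$\alpha_z(x)=\frac1{f'(x)}\Big(\frac1{z-f(x)}-\frac1{z-c_1}\Big).$$

This function vanishes at $0$. Its poles in $V$ are the two preimages $y$ of $z$, which lie in $U\setminus P$, and the residues are $-1/f'(y)^2$. Fix a curve $\Gamma\subset V\setminus\overline U$ winding once around $\overline U$. For $x\in U$, the residue theorem gives

$$\alpha_z(x)=\sum_{f(y)=z}\frac1{f'(y)^2(y-x)}+r(z,x),\qquad r(z,x)=\frac1{2\pi i}\oint_\Gamma\frac{\alpha_z(\xi)}{\xi-x}\,d\xi.$$

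Since $f(\Gamma)$ misses $\overline V$, the function $(z-c_1)r(z,x)$ is bounded and holomorphic on $V\times U$. The identity $\ell(f'\alpha_z)=t\,\ell(\alpha_z\circ f)$ now reads

$$Q_\ell(z)-\frac{\ell(1)}{z-c_1}=tf_*Q_\ell(z)+t\,\ell\big(r(z,f(\cdot))\big).$$

As $f(D)\subset U$, this proves (b).

(c) For any functional $\ell$,

$$SQ_{\ell T_j}(z)=\lambda^2\,\ell\Big(\frac{a_j}{\lambda z-f^j(\lambda\,\cdot)}\Big).$$

For $j=p$ this equals $Q_\ell(z)$, by (1). For $j<p$ it is holomorphic on $G$ and bounded by a constant times $\|\ell\|_D$, by the choice of $D$. This proves the case $n=1$. Iterate, using $\sup_G|Sh|\le|\lambda|^2\sup_G|h|$. ∎

## 5. Proof of Theorem A

### Step 0: bounded backward orbits

Let $(\ell_n)_{n\ge0}$ be a bounded sequence in $\mathcal B^*$ with $\ell_n=\ell_{n+1}\Lambda$. Then $\ell_n(w)=0$ for all $n$, so $\ell_n=\ell_{n+1}L$.

By (S), the formula $\ell_n(v)=\ell_{n+k}(L^kv)$, with $k$ large, extends each $\ell_n$ to a functional on $\mathcal O$. The relation $\ell_n=\ell_{n+1}L$ persists. For each $W$ there are $k$ and $C$ such that

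$$\|\ell_n\|_W\le C\|\ell_{n+k}\|_{\mathcal B^*}\quad\text{for all }n. \tag{5}$$

The functional $\ell_0$ is $1$-invariant. Indeed, if $\alpha(0)=0$, then (4) shows that $L^n[\alpha]\to\alpha'(0)w$ in $\mathcal B$. Therefore

$$\ell_0([\alpha])=\ell_n\big(L^n[\alpha]-\alpha'(0)w\big)\to0.$$

Write $Q=Q_{\ell_0}$. Lemma 5(b), and Lemma 5(c) with $\nu_k=\ell_{n-k}$, give

$$Q-f_*Q\in Y,\qquad S^nQ=Q_{\ell_n}+h_n\quad\text{on }G\setminus P. \tag{6}$$

By (5), the $h_n$ are uniformly bounded on $G$, and they tend uniformly to zero if $\ell_n\to0$. The same holds for $Q_{\ell_n}$ on $A$, since $A$ is at positive distance from $P$. As $F_n(Q)=\int_A|S^nQ|$, we conclude:

$$F_n(Q)\text{ is bounded, and tends to }0\text{ if }\ell_n\to0. \tag{7}$$

### Step 1: there is no eigenvalue of modulus one

Suppose that $\ell\in\mathcal B^*$ satisfies $\ell\Lambda=\mu\ell$ with $|\mu|=1$. Apply Step 0 to $\ell_n=\mu^{-n}\ell$. By (6), (7) and Lemma 3, $\int_U\kappa(Q)<\infty$. Also, by (6),

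$$\mu^nS^nQ=Q+\mu^nh_n. \tag{8}$$

Hence

$$\int_\Delta\kappa(Q+\mu^nh_n)=\int_{\lambda^n\Delta}\kappa(Q)\longrightarrow0.$$

By Lemma 4, $Q$ extends holomorphically to $\Delta\setminus\{0\}$. Taking $n$ with $\lambda^nG\subset\Delta$ in (8), we see that $Q$ extends across all of $P\setminus\{0\}$.

Since $c_1\ne0$, both $f_*Q$ and $Q-f_*Q\in Y$ are now holomorphic at $0$. So $Q$ extends across $0$ too, and Lemma 5(a) gives $\ell=0$.

### Step 2: there is at most one unstable eigenvalue

Let $H=H^\infty(V)$. The inclusion $H\to Y$ has range of codimension one. The operator $f_*:H\to Y$ is compact, because $U\Subset V$ and

$$\|f_*u\|_Y\le2\sup_U\big|(f-c_1)/f'^2\big|\cdot\sup_U|u|.$$

So $I-f_*:H\to Y$ is Fredholm of index $-1$. It is injective: if $u=f_*u$, then Lemma 3 gives $u=0$ on $V\setminus U$. Therefore

$$\dim\,Y/(I-f_*)H=1. \tag{9}$$

Let $E\subset\mathcal B^*$ be the sum of the generalized eigenspaces of $\Lambda^*$ for eigenvalues of modulus greater than $1$. For $\ell\in E$, the backward orbit $\ell_n=(\Lambda^*|_E)^{-n}\ell$ tends to zero. Step 0 thus defines a linear map

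$$E\to Y/(I-f_*)H,\qquad \ell\mapsto Q_\ell-f_*Q_\ell.$$

Suppose $\ell$ is in its kernel. Then, for some $u\in H$, the function $q=Q_\ell-u$ satisfies $q=f_*q$. By (7), $F_n(q)\to0$. Lemma 3 gives $q=0$ on $V\setminus U$, and hence on the connected set $V\setminus P$. So $Q_\ell$ extends across $P$, and $\ell=0$ by Lemma 5(a).

By (9), $\dim E\le1$.

### Step 3: the spectral radius is at least one

The chain rule and (3) give

$$\frac{a_j(c_k)}{d_k}=\frac{\lambda^{-2}}{d_{pk+j-1}}\qquad(k\ge0,\ 1\le j\le p).$$

In particular $1/|d_m|\le C/|d_{\lfloor m/p\rfloor}|$, so $1/|d_m|$ grows at most polynomially. For $0<t<1$ we may therefore define a functional

$$m_t(v)=\sum_{k\ge0}\frac{t^{k+1}}{d_k}\,v(c_k). \tag{10}$$

It is $t$-invariant, because $f'(c_0)=0$ and $d_k=f'(c_k)d_{k-1}$. Moreover, for $\frac12\le t<1$,

$$m_{t^p}(L_tv)=\lambda^{-2}\sum_{k\ge0}\sum_{j=1}^p\frac{t^{pk+j}}{d_{pk+j-1}}\,v(c_{pk+j-1})=\lambda^{-2}m_t(v).$$

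Put $t_n=2^{-1/p^n}$ and $\nu_n=\lambda^{-2n}m_{t_n}$. Then $\nu_{n+1}=\nu_nL_{t_{n+1}}$. Invariance with $\alpha(z)=z$ gives $\nu_n(w)=(1-t_n)\nu_n(f)$. Since $t_n\to1$, these two identities imply

$$\|\nu_{n+1}-\nu_n\Lambda\|_{\mathcal B^*}=o\big(\|\nu_n\|_{\mathcal B^*}\big).$$

Suppose that $\Lambda$ has spectral radius less than $1$. It is then a strict contraction in an equivalent norm, so $\nu_n\to0$ in $\mathcal B^*$. By (S), $\|\nu_n\|_D\to0$ as well.

Each $Q_{\nu_n}$ is a sum of kernels $1/(z-c_k)$, $k\ge1$, with nonzero, absolutely summable coefficients. It is therefore integrable on $V$, so $F_m(Q_{\nu_n})\to0$ as $m\to\infty$. Lemmas 3 and 5(b) now give $\int_U\kappa(Q_{\nu_n})\to0$.

By Lemma 5(c), $S^nQ_{\nu_n}=Q_{\nu_0}+h_n$ with $h_n$ uniformly bounded on $G$. Thus

$$\int_\Delta\kappa(Q_{\nu_0}+h_n)=\int_{\lambda^n\Delta}\kappa(Q_{\nu_n})\longrightarrow0.$$

By Lemma 4, $Q_{\nu_0}$ extends holomorphically to $\Delta\setminus\{0\}$.

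Choose $c_k\in\Delta\setminus\{0\}$. Integrate $Q_{\nu_0}$ over a small cycle that surrounds the level-$n$ piece containing $c_k$ and no other point of $P$. For large $n$ the integral vanishes, so the coefficients of the kernels with poles in that piece sum to zero. As $n\to\infty$, this sum tends to the coefficient of $1/(z-c_k)$, which is nonzero. This is a contradiction.

Since $\Lambda$ is compact, Steps 1–3 prove Theorem A. ∎

## 6. Proof of Theorem B

It suffices to prove the theorem for the iterate of $\mathcal R$ fixed in Section 2. The general case follows by applying this to the first few renormalizations of $g$.

We use three standard facts: the measurable Riemann mapping theorem with holomorphic dependence on parameters [AB], the extension and compactness properties of quasiconformal maps [LV], and the density of periodic points in $\partial K$ [DH1].

**Orbits near $f$.** *There is $\theta<1$ such that every $\mathcal R$-orbit staying in a sufficiently small neighbourhood of $f$ converges to $f$ at rate $O(\theta^n)$.*

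This is the usual consequence of hyperbolicity. Take an adapted norm $\max(\|v^s\|,\|v^u\|)$ for $v=g-f$. Near $f$, the cone $\|v^u\|\ge\|v^s\|$ is preserved, and norms in it grow by a fixed factor greater than $1$. An orbit that stays near $f$ therefore avoids this cone, except possibly at $v=0$. Its norm then equals $\|v^s\|$ and contracts by a fixed factor $\theta<1$.

**A disc of deformations.** Let $g$ be as in Theorem B. Restrict the conjugacy from $f$ to $g$ to a smaller neighbourhood of $K$, and extend it quasiconformally to $\mathbb C$. Its Beltrami coefficient $\eta$ is $f$-invariant near $K$. Let $\eta_n$ be the pull-back of $\eta$ by $z\mapsto\lambda^nz$. Fix a domain $\Omega\Subset\Omega''\Subset\Omega'$. By Lemma 1, $\eta_n$ is $f$-invariant on $\Omega''$ for all $n\ge n_0$.

For $|s|<1/\|\eta\|_\infty$, let $\psi_{n,s}$ be the quasiconformal homeomorphism of $\mathbb C$ that fixes $0$ and $1$ and has coefficient $s\eta_n$. For $n\ge n_0$, the map

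$$g_{n,s}=\psi_{n,s}\circ f\circ\psi_{n,s}^{-1}$$

is holomorphic on $\psi_{n,s}(\Omega'')$, and $g_{n,1}$ represents $\mathcal R^ng$. Uniqueness of normalized solutions gives $\psi_{n+k,s}(z)=\psi_{n,s}(\lambda^kz)/\psi_{n,s}(\lambda^k)$. So, near $0$,

$$g_{n+k,s}(z)=b^{-1}g_{n,s}^{\,p^k}(bz),\qquad b=\psi_{n,s}(\lambda^k). \tag{11}$$

As $s\to0$, the maps $\psi_{n,s}^{\pm1}$ tend to the identity locally uniformly, and uniformly in $n$. For small $s$, the sequence $(g_{n,s})_{n\ge n_0}$ is therefore an $\mathcal R$-orbit staying near $f$. Hence it converges to $f$.

**Passing to $s=1$.** Let $x$ be a periodic point of $f$, of period $m$. It is an isolated fixed point of $f^m$. For small $s$, the point $\psi_{n,s}(x)$ is a fixed point of $g_{n,s}^m$ close to $x$, so it tends to $x$ as $n\to\infty$. The functions $s\mapsto\psi_{n,s}(x)$ are holomorphic and locally uniformly bounded. By Vitali's theorem,

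$$\psi_{n,1}(x)\to x\quad\text{for every periodic point }x. \tag{12}$$

Every limit of the precompact family $\psi_{n,1}$ thus fixes $\partial K$ pointwise, and so maps $K$ onto $K$. By equicontinuity, there is a connected open neighbourhood $W\subset U$ of $K$ such that

$$\psi_{n,1}(K)\subset W\subset\psi_{n,1}(U)\quad\text{for all large }n.$$

The maps $g_{n,1}$ are uniformly bounded on $W$. By (12), each of their limits agrees with $f$ at all periodic points. Hence $g_{n,1}\to f$ locally uniformly on $W$.

By Lemma 1, we can fix $k$ with $\varphi_{k,j}(\overline\Omega)\subset W$ for all $j\le p^k$. By (12), $\psi_{n,1}(\lambda^k)\to\lambda^k$. So, for large $n$, the right side of (11) with $s=1$ extends $g_{n+k,1}|_W$ to a neighbourhood of $\overline\Omega$, and these extensions converge to $f$ in $\mathcal B_{nor}$.

By (11) with $k=1$, the extensions eventually form an $\mathcal R$-orbit near $f$. The convergence therefore has rate $O(\theta^n)$. ∎

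## References

[AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960), 385–404.

[AL] A. Avila, M. Lyubich, *The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes*, Publ. Math. IHÉS 114 (2011), 171–223.

[DH1] A. Douady, J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985), 287–343.

[DH2] A. Douady, J. H. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993), 263–297.

[EE] J.-P. Eckmann, H. Epstein, *Bounds on the unstable eigenvalue for period doubling*, Comm. Math. Phys. 128 (1990), 427–435.

[Ep] A. Epstein, *Infinitesimal Thurston rigidity and the Fatou–Shishikura inequality*, Stony Brook IMS preprint 1999/1.

[JMS] Y. Jiang, T. Morita, D. Sullivan, *Expanding direction of the period doubling operator*, Comm. Math. Phys. 144 (1992), 509–520.

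[La] O. E. Lanford III, *A computer-assisted proof of the Feigenbaum conjectures*, Bull. Amer. Math. Soc. 6 (1982), 427–434.

[Le] G. Levin, *On an analytic approach to the Fatou conjecture*, Fund. Math. 171 (2002), 177–196.

[LSY] G. Levin, M. Sodin, P. Yuditskii, *A Ruelle operator for a real Julia set*, Comm. Math. Phys. 141 (1991), 119–132.

[LV] O. Lehto, K. I. Virtanen, *Quasiconformal Mappings in the Plane*, Springer, 1973.

[Ly] M. Lyubich, *Feigenbaum–Coullet–Tresser universality and Milnor's hairiness conjecture*, Ann. of Math. 149 (1999), 319–420.

[Ma] P. Makienko, *Remarks on Ruelle operator and invariant line field problem*, arXiv:math/0110093.

[Mc] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton University Press, 1996.

[S1] D. Smania, *On the hyperbolicity of the Feigenbaum fixed point*, arXiv:math/0301118. Published as *On the hyperbolicity of the period-doubling fixed point*, Trans. Amer. Math. Soc. 358 (2006), 1827–1846. Our references are to the arXiv version.

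[S2] D. Smania, *Solenoidal attractors with bounded combinatorics are shy*, Ann. of Math. 191 (2020), 1–79.

[Su] D. Sullivan, *Bounds, quadratic differentials, and renormalization conjectures*, AMS Centennial Publications II (1992), 417–466.
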